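\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\disc}{{\rm disc}}
\newcommand{\gw}{{\rm gw}}
\newcommand{\Var}{{\rm Var}}

\allowdisplaybreaks

\title{Sharp lower bounds for the discrepancy of balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The largest combinatorial discrepancy of $N$ points in $\R^d$, $d\ge 2$, with respect to Euclidean balls has been known since the 1990s to lie between the orders $N^{1/2-1/(2d)}$ and $N^{1/2-1/(2d)}\sqrt{\log N}$. We prove that the upper bound is the true order. In particular, the discrepancy of discs in the plane has order $N^{1/4}\sqrt{\log N}$ and exceeds that of half-planes. The lower bound holds for independent uniform points, except with exponentially small probability.

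The proof decomposes a function into pieces with disjoint supports and discards the pieces that are spoiled by the points. The pieces carry random coefficients, and the norm of their sum is estimated by means of a product test function.

The same method shows that the minimal error of quadrature rules with arbitrary real weights, for indicator functions of balls and the worst probability measure, has order $N^{-1/2-1/(2d)}\sqrt{\log N}$. A variant gives the order of best $N$-term trigonometric approximation in the uniform norm for Sobolev classes of mixed smoothness $r>1/2$, when $d\ge3$ and $2\le p\le\infty$.
\end{abstract}

\section{Introduction}

Let $d\ge2$ and let $\cB$ be the family of closed Euclidean balls in $\R^d$. For a finite signed Borel measure $\nu$ put
$$\|\nu\|_{\cB}:=\sup_{B\in\cB}|\nu(B)|.$$
The (combinatorial) discrepancy of a point set $\cP=\{x_1,\ldots,x_N\}\subseteq\R^d$ is
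$$\disc(\cP):=\min_{\chi\in\{-1,1\}^N}\Big\|\sum_{i=1}^N\chi_i\,\delta_{x_i}\Big\|_{\cB},$$
and $\disc(N,d)$ denotes its maximum over all sets of $N$ points.

There is a related integration problem. For a probability measure $\mu$ on $D=[0,1]^d$ the $N$-th minimal error is
\begin{equation}\label{def:err}
e(N,\mu):=\inf\Big\|\mu-\sum_{i=1}^N a_i\,\delta_{x_i}\Big\|_{\cB},
\end{equation}
where the infimum is over all nodes $x_i\in D$ and all weights $a_i\in\R$. The information complexity $N(\varepsilon,d)$ is the least $N$ such that $e(N,\mu)\le\varepsilon$ for every $\mu$.

The best upper bounds are due to Matou\v{s}ek, Welzl and Wernisch \cite{MWW}. They apply to every set system in which any $m$ sets divide the ground set into $O(m^d)$ classes, and thus to balls in $\R^d$ and to caps on the sphere $\mathbb{S}^d$. They give
\begin{equation}\label{upper}
\disc(N,d)\lesssim N^{\frac12-\frac1{2d}}\sqrt{\log N}\qquad\mbox{and}\qquad
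N(\varepsilon,d)\lesssim \varepsilon^{-\frac{2d}{d+1}}\Big(\log\frac1\varepsilon\Big)^{\frac d{d+1}}.
\end{equation}
The second bound is their theorem on $\varepsilon$-approximations, applied to a large sample from $\mu$, and it is attained with equal weights.

The known lower bound for $\disc(N,d)$ is $N^{1/2-1/(2d)}$. It holds already for half-spaces, see Alexander \cite{Al} and Chazelle, Matou\v{s}ek and Sharir \cite{CMS}, and for half-spaces Matou\v{s}ek \cite{Ma95} proved that it is sharp. On the other hand, Matou\v{s}ek \cite{Ma97} and Alon, R\'onyai and Szab\'o \cite{ARS} found abstract set systems for which the logarithm in the theorem of \cite{MWW} is needed. Whether it is needed for discs and balls has, to the best of our knowledge, remained open; see the book \cite{Ma99} for background. The same factor $\sqrt{\log N}$ separates the lower and upper bounds of Beck \cite{Be84,Be87} for uniform measures.

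We show that both bounds in \eqref{upper} are sharp. In particular,
$$\disc(N,d)\asymp N^{\frac12-\frac1{2d}}\sqrt{\log N}\qquad\mbox{for every $d\ge2$.}$$
For the integration problem the logarithm is needed already for small perturbations of the Lebesgue measure. The Lebesgue measure itself is not covered, so Beck's problem is not decided here.

To handle arbitrary weights we borrow one step from the method of decomposable worst-case functions of Novak and Pillichshammer \cite{NP}, which extends the decomposable kernels of \cite{NW01} and the classical bump functions. They split a worst-case function into pieces with disjoint supports. The nodes meet few pieces, and the other pieces form a fooling function. The critical hypothesis, their property {\bf D4}, is that deleting pieces does not increase the norm. We also discard the pieces that the nodes meet, but our pieces are bump functions with Gaussian coefficients. Then this property holds in expectation for every norm, and concentration of measure allows us to handle all deletions simultaneously. It remains to estimate one expected norm. For this we use a test function that is a product of univariate functions of independent Gaussian variables. It is a Gaussian analogue of the Riesz products of Hal\'asz \cite{Ha}, and its second moment is computed as in Kahane's multiplicative chaos \cite{Ka}.

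A factor $\sqrt{\log N}$ has recently been gained in several problems on axis-parallel boxes. Bilyk, Neumayer and T.~Ullrich \cite{BNU} solved the small ball problem for the Brownian sheet by an inequality that holds outside a set of exponentially small Gaussian measure, and our argument has the same probabilistic character. See also Wengiel \cite{We} for Tusn\'ady's problem, M.~Ullrich \cite{Ul} for the worst measure, and Malykhin and Temlyakov \cite{MT} for entropy numbers and widths.

The method is developed in Section~\ref{sec:gen} and applied to balls and caps in Section~\ref{sec:app1}. In Section~\ref{sec:sparse} we replace a fixed subspace by the set of all sparse trigonometric polynomials. This is applied to best $N$-term approximation in Section~\ref{sec:app2}.

We write $[n]=\{1,\ldots,n\}$ and $(x)_+=\max(x,0)$. The letters $g_1,g_2,\ldots$ denote independent standard Gaussian variables. Constants in $\lesssim$, $\gtrsim$ and $\asymp$ depend only on $d$, and in Section~\ref{sec:app2} also on the parameters of the function class.

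\section{General quadrature rules}\label{sec:gen}

The Gaussian width of a non-empty set $K\subseteq\R^n$ is
$$\gw(K):=\E\sup_{u\in K}\sum_{j=1}^n g_ju_j .$$
It is invariant under translations of $K$. We use three standard facts, see, e.g., \cite{Ve}.
\begin{itemize}
\item {\it Sudakov--Fernique inequality.} If $K'$ is the image of a subset of $K$ under a map with Euclidean Lipschitz constant $L$, then $\gw(K')\le L\,\gw(K)$.
\item {\it Covariance comparison.} If $X,X'$ are centered Gaussian vectors with $\Var\langle X,p\rangle\le\Var\langle X',p\rangle$ for all $p$, then $\E f(X)\le\E f(X')$ for convex $f$. Indeed, $X'$ is distributed as $X$ plus an independent centered vector.
\item {\it Bounded differences.} If a function $f$ of $n$ independent variables changes by at most $2$ when one variable is changed, then each of the events $f\ge\E f+y$ and $f\le \E f-y$, where $y>0$, has probability at most $\exp(-y^2/(2n))$.
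\end{itemize}

\subsection{Decompositions with random signs}

We first show that a set of small width produces few sign patterns, even if some coordinates may be deleted.

\begin{lem}\label{lem1}
Let $K\subseteq\R^n$ be non-empty and let $s_1,\ldots,s_n$ be independent uniform signs.
\begin{enumerate}
\item[(i)] Let $\emptyset\ne A\subseteq[n]$ with $\gw(K)\le|A|/6$, and let $\theta:\R\to\R$ be $2$-Lipschitz. The probability that some $u\in K$ satisfies $\theta(u_j)=s_j$ for all $j\in A$ is at most $\exp(-|A|/8)$.
\item[(ii)] Let $n\ge100$ and $\gw(K)\le n/7$. The probability that some $u\in K$ satisfies $u_j=s_j$ for all but at most $n/100$ indices $j$ is at most $\exp(-n/16)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $S$ be the set of vectors in $\{-1,1\}^A$ of the form $(\theta(u_j))_{j\in A}$ with $u\in K$. We may assume that $S\neq\emptyset$. By the Sudakov--Fernique inequality, $\gw(S)\le |A|/3$. Put
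$$f(s):=\max_{s'\in S}\sum_{j\in A}s_js_j'.$$
Write $g_j=s_j|g_j|$ and apply Jensen's inequality to the variables $|g_j|$. This gives $\E f\le\sqrt{\pi/2}\,\gw(S)\le|A|/2$. If $(s_j)_{j\in A}\in S$, then $f(s)=|A|$. The bounded differences inequality with $y=|A|/2$ proves the claim.

(ii) Let $q=\lfloor n/100\rfloor$. We apply (i), with $\theta$ the identity, to each set $A$ with $n-q$ elements. This is possible because $n/7\le0.99\,n/6$. There are $\binom nq\le(100\,{\rm e})^{n/100}\le\exp(0.057\,n)$ such sets, and $0.057-0.99/8<-1/16$.
\end{proof}

Now let $D$ be any measurable space and let $\cF$ be a class of bounded measurable functions on $D$. For finite signed measures $\nu$ on $D$ put $\|\nu\|_{\cF}=\sup_{f\in\cF}|\int f\rd\nu|$, and define $e(N,\mu)$ by \eqref{def:err} with $\|\cdot\|_\cF$. Assume that we are given bounded measurable functions $h_1,\ldots,h_n$ and finite measures $\mu_s$, $s\in\{-1,1\}^n$, with the following properties:
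\begin{enumerate}
\item[{\bf D1}] the sets $\{x\in D: h_j(x)\ne0\}$ are pairwise disjoint;
\item[{\bf D2}] there are $\alpha>0$ and $\gamma_1,\ldots,\gamma_n\in\R$ such that $\int h_j\rd\mu_s=\gamma_j+\alpha s_j$ for all $j$ and $s$;
\item[{\bf D3}] for some $W\in(0,\infty)$ we have
$$\E\sup_{\|\nu\|_{\cF}\le1}\int\sum_{j=1}^n g_jh_j\rd\nu\le W.$$
\end{enumerate}

\begin{thm}\label{thm1}
Assume {\bf D1}--{\bf D3} and let $1\le N\le n/100$. Then, for all but a fraction $\exp(-n/16)$ of the vectors $s\in\{-1,1\}^n$,
$$e(N,\mu_s)\ge\frac{\alpha\, n}{7\,W}.$$
\end{thm}

\begin{proof}
Let $K$ be the set of all vectors $u$ with $u_j=(\int h_j\rd\nu-\gamma_j)/\alpha$, where $\|\nu\|_\cF\le\alpha n/(7W)$. By {\bf D3} we have $\gw(K)\le n/7$. If the assertion fails for $s$, then some $\nu=\mu_s-\sum_{i=1}^Na_i\delta_{x_i}$ yields an element $u$ of $K$. By {\bf D1}, all but at most $N$ of the functions $h_j$ vanish at every node. For these $j$ we have $u_j=s_j$ by {\bf D2}, whatever the weights are. Now apply Lemma~\ref{lem1}(ii).
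\end{proof}

\subsection{A product test function}\label{sec:prod}

The next theorem is our tool for verifying {\bf D3}. Let $(T,\tau)$ be a probability space and let $v_1,\ldots,v_q$ be bounded measurable real functions on $T$. Consider the Gaussian field
$$G(t)=\sum_{i=1}^q g_iv_i(t)\qquad\mbox{with covariance}\qquad k(t,t')=\sum_{i=1}^q v_i(t)v_i(t').$$
For $\lambda>0$ put
\begin{equation}\label{def:J}
J(\lambda):=\lambda^{12}\int_T\int_T k(t,t')^6\exp\big(6\lambda^2|k(t,t')|\big)\rd\tau(t)\rd\tau(t').
\end{equation}

\begin{thm}\label{thm2}
Let $V$ be a subspace of the real space $L_2(\tau)$ with $\dim V\le n$. Then for every $\lambda>0$ we have
$$\E\sup_{w\in V,\ \|w\|_\infty\le1}\int_T w\,G\rd\tau\le\frac{1+(nJ(\lambda))^{1/4}}{\lambda}.$$
\end{thm}

\begin{proof}
For real $\lambda$ define
\begin{equation}\label{def:Z}
Z_\lambda(t):=\prod_{i=1}^q\exp\Big(\lambda g_iv_i(t)-\frac{\lambda^2v_i(t)^2}2\Big),\qquad
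Y_\lambda:=\frac{Z_\lambda-Z_{-\lambda}}2,\qquad R_\lambda:=Y_\lambda-\lambda G.
\end{equation}
Since $Z_{\lambda}(t)$ is positive and has mean one, $\E\|Y_\lambda\|_1\le1$. Integrating factor by factor we find
$$\E Z_\lambda(t)Z_{\lambda'}(t')=\exp(\lambda\lambda'k(t,t'))\qquad\mbox{and}\qquad \E Z_\lambda(t)G(t')=\lambda k(t,t').$$
Hence the covariance of $R_\lambda$ is
\begin{equation}\label{def:H}
H_\lambda(t,t'):=\E R_\lambda(t)R_\lambda(t')=\sinh(\lambda^2k(t,t'))-\lambda^2k(t,t').
\end{equation}
From $|\sinh y-y|\le|y|^3{\rm e}^{|y|}/6$ we get, with norms in $L_2(\tau\otimes\tau)$,
\begin{equation}\label{est:H}
\|H_\lambda\|_2^2\le J(\lambda)\qquad\mbox{and}\qquad\|H_{\sqrt3\lambda}\|_2^2\le 21\,J(\lambda).
\end{equation}
The second bound will be used in Section~\ref{sec:sparse}.

For every $w$ with $\|w\|_\infty\le1$ we have
\begin{equation}\label{basic}
\lambda\int wG\rd\tau\le\|Y_\lambda\|_1+\Big|\int wR_\lambda\rd\tau\Big|.
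\end{equation}
If also $w\in V$, then the last term is at most $\|P_VR_\lambda\|_2$, where $P_V$ is the orthogonal projection onto $V$. With an orthonormal basis $(w_i)$ of $V$, the Cauchy--Schwarz inequality gives
$$\E\|P_VR_\lambda\|_2^2=\int\!\!\int H_\lambda(t,t')\sum_iw_i(t)w_i(t')\rd\tau(t)\rd\tau(t')\le\sqrt n\,\|H_\lambda\|_2\le (nJ(\lambda))^{1/2}.$$
Take the supremum and then the expectation in \eqref{basic}.
\end{proof}

\begin{remark}\rm
If $|k|\le1$, the trivial bound in Theorem~\ref{thm2} is $1$. The theorem gains a factor of order $\sqrt{\log n}$ as soon as $\int\!\int k^6\le n^{-1-\eta}$ for a fixed $\eta>0$. In the next section this saving comes from the radius, since balls have $d+1$ parameters. Half-spaces have only $d$ parameters, and by \cite{Ma95} no gain is possible for them.
\end{remark}

\section{Applications: Part 1}\label{sec:app1}

In this section $D=[0,1]^d$, and $\cF$ consists of the indicator functions of balls, restricted to $D$.

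\subsection{Random sums of bump functions}

Fix a $C^\infty$-function $h$ with compact support in $(0,1)^d$ such that $|h|\le1$ and $\int h=0$. We choose it so that $h=1$ on a cube $U$ and $h=0$ on a cube $U'$, where $U,U'\subseteq(0,1)^d$ have the same positive volume. For $m\ge2$ divide $D$ into $n=m^d$ congruent cubes, called cells. Let $h_j$, $U_j$ and $U_j'$ be the scaled copies of $h$, $U$ and $U'$ in the $j$-th cell. Then {\bf D1} holds.

\begin{lem}\label{lem2}
Property {\bf D3} holds with $W=C_d\, m^{(d+1)/2}/\sqrt{\log m}$, where $C_d$ depends only on $d$.
\end{lem}

\begin{proof}
{\it Step 1: Balls on the torus.} Let $\T^d=\R^d/\Z^d$, and let $\tau$ be the normalized Lebesgue measure on $T=\T^d\times[\frac18,\frac14]$. For $t=(c,r)\in T$ let $B_t\subseteq\T^d$ be the closed ball with center $c$ and radius $r$. We regard a measure $\nu$ on $D$ as a measure on $\T^d$. The preimage of $B_t$ in $D$ is cut out by at most $2^d$ disjoint balls, and so
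\begin{equation}\label{per}
|\nu(B_t)|\le2^d\|\nu\|_\cB .
\end{equation}
For a continuous real function $f$ on $\T^d$ put $\|f\|_*:=\sup\int f\rd\nu$, where the supremum is over all signed measures $\nu$ on $D$ with $\|\nu\|_\cB\le1$. We have to estimate $\E\|F\|_*$ for $F=\sum_jg_jh_j$.

For $\xi\in\Z^d\setminus\{0\}$ the Fourier coefficient of the indicator function of $B_{(0,r)}$ is real and even in $\xi$. By the asymptotics of the Bessel function of order $d/2$, it equals
$$b_r(\xi)=\frac{r^{(d-1)/2}}{\pi\,|\xi|^{(d+1)/2}}\cos\Big(2\pi r|\xi|-\frac{(d+1)\pi}4\Big)+O\big(|\xi|^{-(d+3)/2}\big),$$
uniformly for $r\in[\frac18,\frac14]$. As in the Fourier method of Beck \cite{Be87}, we average over the radius and obtain
\begin{equation}\label{bessel}
b_r(\xi)^2\lesssim|\xi|^{-d-1}\qquad\mbox{and}\qquad\beta(\xi):=8\int_{1/8}^{1/4}b_r(\xi)^2\rd r\gtrsim|\xi|^{-d-1}.
\end{equation}
For the finitely many small $\xi$ we use here that $r\mapsto b_r(\xi)$ is analytic and not identically zero.

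{\it Step 2: A Gaussian field on $T$.} Fix even real $C^\infty$-functions $\eta_0,\eta_1$ on $\R^d$ as follows. The function $\eta_0$ equals $1$ for $1\le|\xi|\le2$ and vanishes unless $\frac12\le|\xi|\le4$. The function $\eta_1$ equals $1$ for $|\xi|\le4$ and vanishes for $|\xi|>8$. For $M\in\{1,2,4,\ldots\}$ let $\Phi$ and $\Theta$ be the trigonometric polynomials with Fourier coefficients $\eta_0(\xi/M)$ and $\eta_1(\xi/M)$, respectively. By Poisson summation they are periodizations of rescaled Schwartz functions. With $\delta:=M^{-19/20}$ we therefore have
\begin{equation}\label{kernels}
\|\Phi\|_1+\|\Theta\|_1\lesssim1,\qquad\int_{\T^d}\Phi=0,\qquad\int_{{\rm dist}(y,0)>\delta}|\Phi(y)|\rd y\lesssim M^{-2}.
\end{equation}
Let $(p_i)$ be an orthonormal basis of the space of real trigonometric polynomials with frequencies $|\xi|\le4M$, and let $\Omega=\sum_ig_ip_i$. Put
$$\psi_t:={\bf 1}_{B_t}*\Phi\qquad\mbox{and}\qquad G(t):=\sqrt M\,\langle\psi_t,\Omega\rangle .$$
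For $t=(c,r)$ and $t'=(c',r')$ the covariance of $G$ is
$$k(t,t')=M\langle\psi_t,\psi_{t'}\rangle=M\sum_\xi\eta_0(\xi/M)^2\,b_r(\xi)\,b_{r'}(\xi)\,{\rm e}^{2\pi{\rm i}\,\xi\cdot(c-c')}.$$
This sum has $O(M^d)$ terms, each of size $O(M^{-d-1})$ by \eqref{bessel}. The triangle inequality and Parseval's identity give, with a constant $C_0=C_0(d)$,
\begin{equation}\label{k1}
|k|\le C_0\qquad\mbox{and}\qquad\int_{\T^d}k(t,t')^2\rd c\lesssim M^{-d}\quad\mbox{for all $r$ and $t'$.}
\end{equation}

{\it Step 3: Different radii are nearly uncorrelated.} We claim that, for sufficiently large $M$,
\begin{equation}\label{k2}
|k(t,t')|\lesssim M^{-1/6}\qquad\mbox{whenever}\quad|r-r'|\ge M^{-1/2}.
\end{equation}
Consider the shell $S_t=\{x\in\T^d:|{\rm dist}(x,c)-r|\le\delta\}$. Since
$$\psi_t(x)=\int\big({\bf 1}_{B_t}(x-y)-{\bf 1}_{B_t}(x)\big)\Phi(y)\rd y,$$
it follows from \eqref{kernels} that $|\psi_t|\lesssim1$ everywhere and $|\psi_t|\lesssim M^{-2}$ outside $S_t$. Hence
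\begin{equation}\label{k3}
|k(t,t')|\lesssim M\,{\rm Vol}(S_t\cap S_{t'})+M^{-1}.
\end{equation}
A lift of $S_t$ to $\R^d$ meets at most $3^d$ lifts of $S_{t'}$. So it suffices to consider two shells in $\R^d$, whose centers we again call $c$ and $c'$. Let $z=c-c'$, and write a point of the first shell as $c+\rho\omega$ with $|\rho-r|\le\delta$ and $|\omega|=1$. It lies in the second shell if and only if
$$r'-\delta\le|z+\rho\omega|\le r'+\delta.$$
This forces $|z|\ge|r-r'|-2\delta\ge M^{-1/2}/2$. After squaring, it also confines $2\rho\,z\cdot\omega$ to an interval of length $4r'\delta$. For fixed $\rho$, the coordinate $y=\omega\cdot z/|z|$ therefore lies in an interval of length $O(\delta M^{1/2})$. Under the surface measure this coordinate has a density proportional to $(1-y^2)^{(d-3)/2}\le(1-y^2)^{-1/2}$, because $d\ge2$. So the admissible $\omega$ have measure $O((\delta M^{1/2})^{1/2})$. Integration over $\rho$ gives
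$${\rm Vol}(S_t\cap S_{t'})\lesssim\delta^{3/2}M^{1/4}=M^{-47/40}.$$
Since $7/40>1/6$, the claim \eqref{k2} follows from \eqref{k3}.

Now choose $\lambda^2=(\log M)/(24C_0)$, so that $\exp(6\lambda^2|k|)\le M^{1/4}$. If $|r-r'|\ge M^{-1/2}$, then $k^6\lesssim M^{-2/3}k^2$. The other pairs of radii have measure $O(M^{-1/2})$, and for them $k^6\lesssim k^2$. With \eqref{k1} we obtain
\begin{equation}\label{Jballs}
J(\lambda)\lesssim(\log M)^6\,M^{1/4}\,\big(M^{-2/3}+M^{-1/2}\big)\,M^{-d}\lesssim M^{-d}.
\end{equation}

{\it Step 4: One frequency band.} Let $V$ be the space of all functions $t\mapsto\int_{B_t}p(x)\rd x$, where $p$ is a real trigonometric polynomial with frequencies $|\xi|\le8M$. Then $\dim V\lesssim M^d$. If $\|\nu\|_\cB\le1$, the function
$$w_\nu(t):=\int_{B_t}(\nu*\Theta)(x)\rd x=\int_{\T^d}\nu(B_t-y)\,\Theta(y)\rd y$$
belongs to $V$, and $\|w_\nu\|_\infty\lesssim1$ by \eqref{per} and \eqref{kernels}. As functions of $c$, the functions $w_\nu$ and $G$ have the Fourier coefficients
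$$\eta_1(\xi/M)\,b_r(\xi)\,\widehat\nu(\xi)\qquad\mbox{and}\qquad\sqrt M\,\eta_0(\xi/M)\,b_r(\xi)\,\widehat\Omega(\xi).$$
Since $\eta_0\eta_1=\eta_0$, Parseval's identity yields
$$\int_Tw_\nu G\rd\tau=\int F_M\rd\nu,\qquad\mbox{where}\quad
F_M(x):=\sqrt M\sum_{\xi\ne0}\eta_0(\xi/M)\,\beta(\xi)\,\widehat\Omega(\xi)\,{\rm e}^{2\pi{\rm i}\,\xi\cdot x}.$$
Theorem~\ref{thm2} and \eqref{Jballs} now show that
\begin{equation}\label{band}
\E\|F_M\|_*\lesssim\frac1{\sqrt{\log(2M)}}
\end{equation}
for large $M$. For the finitely many remaining $M$ it suffices that the left-hand side is finite. This is so because \eqref{per} gives $|b_r(\xi)\widehat\nu(\xi)|\le2^d$ for all $r$, and hence $|\widehat\nu(\xi)|\le2^d\beta(\xi)^{-1/2}$.

{\it Step 5: Summation over the bands.} Let $P_M$ be the orthogonal projection onto the frequencies $M\le|\xi|<2M$, and let $p$ be a real trigonometric polynomial. By \eqref{bessel},
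$$\Var\langle F_M,p\rangle\gtrsim M^{-2d-1}\|P_Mp\|_2^2.$$
Let $\Delta$ be the Laplacian and $a\in\{0,d\}$. The functions $\Delta^ah_j$ have disjoint supports and satisfy $\|\Delta^ah_j\|_2^2\lesssim m^{4a-d}$. By Bessel's inequality,
$$\Var\langle P_MF,p\rangle=\sum_{j=1}^n\langle\Delta^ah_j,\Delta^{-a}P_Mp\rangle^2\lesssim m^{-d}\Big(\frac mM\Big)^{4a}\|P_Mp\|_2^2.$$
Covariance comparison and \eqref{band} give
$$\E\|P_MF\|_*\lesssim m^{-d/2}\min\Big(1,\frac mM\Big)^{2d}\,\frac{M^{d+1/2}}{\sqrt{\log(2M)}}.$$
The function $F$ is smooth and has mean zero, so $F=\sum_MP_MF$ uniformly and $\|F\|_*\le\sum_M\|P_MF\|_*$. The above bounds increase geometrically for $M\le m$ and decrease geometrically for $M\ge m$. Their sum is $O(m^{(d+1)/2}/\sqrt{\log m})$.
\end{proof}

\subsection{Discrepancy of balls and spherical caps}

We can now prove the main result.

\begin{cor}\label{cor1}
For every $d\ge2$ there is a $c_d>0$ with the following property. If $\cP$ consists of $N\ge2$ independent uniform points in $[0,1]^d$, then with probability at least $1-2\exp(-c_dN)$,
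$$\disc(\cP)\ge c_d\,N^{\frac12-\frac1{2d}}\sqrt{\log N}.$$
In particular,
$$\disc(N,d)\asymp N^{\frac12-\frac1{2d}}\sqrt{\log N}\qquad\mbox{for all $N\ge2$.}$$
The largest discrepancy of $N$ points on $\mathbb{S}^d$ with respect to spherical caps has the same order.
\end{cor}

\begin{proof}
Take $m=\lceil N^{1/d}\rceil$, so that $N\le n\le2^dN$. Let $A$ be the set of all $j$ such that the $j$-th cell contains exactly one point of $\cP$ and this point lies in $U_j\cup U_j'$. All other pieces are discarded. With $\gamma:={\rm Vol}(U)/{\rm e}$ we have
$$\E|A|=2\,{\rm Vol}(U)\,N\Big(1-\frac1n\Big)^{N-1}\ge2\gamma N.$$
Moving one point changes $|A|$ by at most $2$. Hence $|A|\ge\gamma N$, except with probability at most $\exp(-\gamma^2N/2)$.

For $j\in A$ let $s_j=1$ if the point lies in $U_j$, and $s_j=-1$ if it lies in $U_j'$. Given $A$, these are independent uniform signs. For any coloring $\chi$ and $\nu=\sum_i\chi_i\delta_{x_i}$ we have
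$$2\,\Big|\int h_j\rd\nu\Big|-1=s_j\qquad\mbox{for all $j\in A$.}$$
Take $W$ from Lemma~\ref{lem2}. Let $K$ be the set of all vectors $(\int h_j\rd\nu)_{j\in[n]}$, where $\nu$ ranges over all signed measures on $D$ with $\|\nu\|_\cB\le\gamma N/(6W)$. This set does not depend on $\cP$, and $\gw(K)\le\gamma N/6$. Apply Lemma~\ref{lem1}(i) with $\theta(y)=2|y|-1$, conditionally on $A$. It follows that
$$\mathbb{P}\Big(\disc(\cP)\le\frac{\gamma N}{6W}\Big)\le\exp(-\gamma^2N/2)+\exp(-\gamma N/8).$$
Since $N/W\asymp N^{1/2-1/(2d)}\sqrt{\log N}$, this proves the first assertion.

The second assertion follows from the first and \eqref{upper}; for bounded $N$ use $\disc(N,d)\ge1$. Finally, the inverse stereographic projection maps every ball in $\R^d$ onto a cap of $\mathbb{S}^d$. So the lower bound carries over to caps, and the upper bound is again that of \cite{MWW}.
\end{proof}

\subsection{Integration of indicator functions of balls}

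Let $\varrho_0$ be a continuous probability density on $D$, and let $0<\kappa\le\min\varrho_0$. For $N\ge2$ take $m=\lceil(100N)^{1/d}\rceil$. Let $\mu_s$ be the probability measure with density $\varrho_0+\kappa\sum_js_jh_j$. Then {\bf D2} holds with $\gamma_j=\int h_j\varrho_0$ and $\alpha=\kappa\|h\|_2^2/n$. Theorem~\ref{thm1} and Lemma~\ref{lem2} give the first part of the following result.

\begin{cor}\label{cor2}
Let $d\ge2$, and let $\varrho_0$ and $\kappa$ be as above. For every $N\ge2$ there is a probability measure $\mu$ with a continuous density $\varrho$ such that $\|\varrho-\varrho_0\|_\infty\le\kappa$ and
$$e(N,\mu)\gtrsim\kappa\,N^{-\frac12-\frac1{2d}}\sqrt{\log N}.$$
In particular,
$$N(\varepsilon,d)\asymp\varepsilon^{-\frac{2d}{d+1}}\Big(\log\frac1\varepsilon\Big)^{\frac d{d+1}}\qquad\mbox{for all $\varepsilon\in(0,\tfrac12)$.}$$
\end{cor}

For the second part take $\varrho_0=1$ and $\kappa=1$, solve the inequality for $N$, and compare with \eqref{upper}. Thus arbitrary real weights do not improve the order attained by equal weights.

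\begin{remark}\rm
The measure in Corollary~\ref{cor2} depends on $N$. For a fixed measure, let $(\kappa_N)$ be any positive sequence that tends to zero, and consider the complete metric space of continuous probability densities with the uniform distance. For each $N_0$, the densities that satisfy
$$e(N,\mu)>\kappa_N\,N^{-\frac12-\frac1{2d}}\sqrt{\log N}$$
for some $N\ge N_0$ form an open set, because $e(N,\mu)$ is a Lipschitz function of the density. This set is dense by Corollary~\ref{cor2}, since strictly positive densities are dense. By Baire's theorem, a generic continuous density satisfies the inequality for infinitely many $N$.
\end{remark}

\section{Sparse trigonometric polynomials}\label{sec:sparse}

In Theorem~\ref{thm2} the subspace $V$ is fixed in advance. For stationary fields on the torus we can instead allow any $n$ frequencies, chosen after $G$ is known. Let $\Sigma_n$ be the set of trigonometric polynomials on $\T^d$ with at most $n$ non-zero Fourier coefficients.

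\begin{thm}\label{thm3}
In the setting of Section~\ref{sec:prod}, let $T=\T^d$ with the Lebesgue measure, and assume that $k(x,y)$ depends only on $x-y$. Then for every $\lambda>0$ we have
$$\E\sup_{\substack{w\in\Sigma_n\ {\rm real}\\ \|w\|_\infty\le1}}\int_{\T^d}w(x)\,G(x)\rd x\le\frac{1+3\,(nJ(\lambda))^{1/4}}\lambda.$$
\end{thm}

\begin{proof}
We start from \eqref{basic}. For $w\in\Sigma_n$ with $\|w\|_2\le1$, two applications of the Cauchy--Schwarz inequality give
$$\Big|\int wR_\lambda\Big|\le\Big(n\sum_{\xi\in\Z^d}|\widehat{R_\lambda}(\xi)|^4\Big)^{1/4}.$$
For functions $f$ of the Gaussian vector $g$ let $\mathcal{O}f(g)=\E_{g'}f(g/\sqrt3+\sqrt{2/3}\,g')$, where $g'$ is an independent copy of $g$. Nelson's hypercontractive inequality \cite{Ne} states that $\E|\mathcal{O}f|^4\le(\E|f|^2)^2$. It holds for complex $f$ as well, since $|\mathcal{O}f|\le\mathcal{O}|f|$.

From \eqref{def:Z} we see that $\mathcal{O}Z_{\pm\sqrt3\lambda}=Z_{\pm\lambda}$ and $\mathcal{O}G=G/\sqrt3$. Hence $\mathcal{O}R_{\sqrt3\lambda}=R_\lambda$. Viewing $H_{\sqrt3\lambda}$ as a function of $x-y$, we get from \eqref{def:H} that
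$$\E|\widehat{R_\lambda}(\xi)|^4\le\Big(\E|\widehat{R_{\sqrt3\lambda}}(\xi)|^2\Big)^2=\widehat{H_{\sqrt3\lambda}}(\xi)^2.$$
By Parseval's identity and \eqref{est:H}, the sum over $\xi$ is at most $21J(\lambda)$. Jensen's inequality and $21^{1/4}<3$ finish the proof.
\end{proof}

\section{Applications: Part 2}\label{sec:app2}

For $r>0$ and fixed phases $\vartheta_1,\ldots,\vartheta_d\in\R$ let
$$\mathcal{K}_r(x)=\prod_{j=1}^d\Big(1+2\sum_{l=1}^\infty l^{-r}\cos(2\pi lx_j-\vartheta_j)\Big).$$
The Sobolev class of mixed smoothness is ${\bf W}_p^r=\{\mathcal{K}_r*\varphi:\|\varphi\|_p\le1\}$. The error of best $N$-term trigonometric approximation in the uniform norm is
$$\sigma_N({\bf W}_p^r):=\sup_{f\in{\bf W}_p^r}\ \inf_{P\in\Sigma_N}\|f-P\|_\infty.$$
Finding its order is one of the outstanding open problems of \cite{DTU}; see also \cite{TU}. For $2\le p\le\infty$ and $r>1/2$, Temlyakov \cite{Te15} proved that
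\begin{equation}\label{upper2}
\sigma_N({\bf W}_p^r)\le\sigma_N({\bf W}_2^r)\lesssim N^{-r}(\log N)^{(d-1)r+1/2}.
\end{equation}
The best lower bound known to us, due to Kashin and Temlyakov \cite{KT}, lacks the factor $\sqrt{\log N}$. The entropy bounds of \cite{BNU,MT} do not supply this factor directly, because a free choice of $N$ frequencies from a cube of polynomial size carries entropy of order $N\log N$.

\subsection{A stationary field on the hyperbolic cross}

For $\ell\ge2d$ let $\mathcal{H}=\{b\in\N^d:b_1+\cdots+b_d=\ell\}$, so that $|\mathcal{H}|\asymp\ell^{d-1}$. Let $Q$ be the set of all $\xi\in\N^d$ for which there is a $b\in\mathcal{H}$ with $\xi_j\le2^{b_j-1}$ for all $j$. Then $n:=|Q|\asymp2^\ell\ell^{d-1}$. Consider the average of normalized Fej\'er kernels
$$k(x):=\frac1{|\mathcal{H}|}\sum_{b\in\mathcal{H}}\ \prod_{j=1}^d\Big(\frac{\sin(\pi2^{b_j}x_j)}{2^{b_j}\sin(\pi x_j)}\Big)^2.$$
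The $j$-th factor has the Fourier coefficients $2^{-b_j}(1-2^{-b_j}|\xi_j|)_+$. Hence
\begin{equation}\label{khat}
0\le k\le1,\qquad\widehat k\ge0,\qquad\widehat k(\xi)\gtrsim1/n\quad\mbox{for $\xi\in Q$.}
\end{equation}
Let $G$ be a centered real Gaussian trigonometric polynomial with covariance $k(x-y)$.

We estimate $J(\lambda)$. Let $x\in[-\frac12,\frac12]^d$ satisfy $2^{-a_j-1}<|x_j|\le2^{-a_j}$ with $a\in\N^d$, and put $i=a_1+\cdots+a_d-\ell$. The product that belongs to $b$ is at most $4^{-q}$, where $q=\sum_j(b_j-a_j)_+\ge(-i)_+$. For given $q$, every difference $b_j-a_j$ lies in $[-q-i,q]$. This leaves at most $(2q+i+1)^{d-1}$ choices of $b\in\mathcal{H}$. Summing over $q$ we obtain
$$k(x)\lesssim4^{-(-i)_+}\Big(\frac{1+|i|}\ell\Big)^{d-1}.$$
Since $k\le1$, it also follows that $k(x)\le k(x)^{1/(d-1)}\le C_1(1+|i|)/\ell$ with $C_1=C_1(d)$. The points $x$ with a given value of $i$ have measure at most $(\ell(1+|i|))^{d-1}2^{-\ell-i}$. For $\lambda^2\le\ell/(24C_1)$ we conclude that
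$$\int_{\T^d} k^6\exp(6\lambda^2k)\lesssim\frac{2^{-\ell}}{\ell^{5(d-1)}}\sum_{i\in\Z}(1+|i|)^{7(d-1)}\,2^{-|i|}\,{\rm e}^{(1+|i|)/4}\lesssim\frac{2^{-\ell}}{\ell^{5(d-1)}},$$
and therefore
\begin{equation}\label{Jcross}
nJ(\lambda)\lesssim\lambda^{12}\,\ell^{-4(d-1)}.
\end{equation}

\subsection{Best $N$-term approximation in the uniform norm}

The pieces are now the orthonormal functions $h_\xi(x)=\sqrt2\cos(2\pi\xi\cdot x)$, $\xi\in Q$, whose supports are disjoint on the Fourier side.

\begin{cor}\label{cor3}
Let $d\ge3$, $2\le p\le\infty$ and $r>1/2$. Then
$$\sigma_N({\bf W}_p^r)\asymp N^{-r}(\log N)^{(d-1)r+1/2}\qquad\mbox{for all $N\ge2$.}$$
\end{cor}

\begin{proof}
By \eqref{upper2} only the lower bound is needed. Choose the least $\ell\ge2d$ with $n\ge100N$. Then $n\asymp N$ and $\ell\asymp\log N$. Put $\lambda^2=\ell/(24C_1)$. Since $d\ge3$, the right-hand side of \eqref{Jcross} is bounded.

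Let $K$ be the set of all vectors $(\langle w,h_\xi\rangle)_{\xi\in Q}$, where $w\in\Sigma_{3n}$ is real and $\|w\|_\infty\le c\lambda\sqrt n$. By \eqref{khat}, the covariance of $\sum_{\xi\in Q}g_\xi h_\xi$ is dominated by that of a constant multiple of $\sqrt n\,G$. Covariance comparison and Theorem~\ref{thm3} give $\gw(K)\lesssim c\,n$. Fix $c=c(d)>0$ so small that $\gw(K)\le n/7$.

For $s\in\{-1,1\}^Q$ let $f_s=\sum_{\xi\in Q}s_\xi h_\xi$. Suppose that $\|f_s-P\|_\infty\le c\lambda\sqrt n$ for some $P\in\Sigma_N$. Then $w=f_s-{\rm Re}\,P$ yields an element of $K$, and $\langle w,h_\xi\rangle=s_\xi$ for all but at most $N$ frequencies $\xi\in Q$. By Lemma~\ref{lem1}(ii), this happens for less than half of all $s$.

Let $p<\infty$. We have $f_s=\mathcal{K}_r*\varphi_s$ with
$$\varphi_s(x)=\sqrt2\sum_{\xi\in Q}s_\xi\,(\xi_1\cdots\xi_d)^r\cos(2\pi\xi\cdot x+\vartheta_1+\cdots+\vartheta_d).$$
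By the inequalities of Khintchine and Markov, $\|\varphi_s\|_p\lesssim2^{r\ell}\sqrt n$ for at least half of all $s$. So there is an $s$ with this property for which the uniform distance from $f_s$ to $\Sigma_N$ is at least $c\lambda\sqrt n$. It follows that
$$\sigma_N({\bf W}_p^r)\gtrsim2^{-r\ell}\lambda\asymp N^{-r}(\log N)^{(d-1)r+1/2}.$$

Finally let $p=\infty$. If $\|\varphi\|_4\le1$ and $L>0$, then $\varphi\,{\bf 1}_{\{|\varphi|\le L\}}$ is bounded by $L$, and the rest of $\varphi$ has $L_2$-norm at most $1/L$. Therefore
$$\sigma_{2N}({\bf W}_4^r)\le L\,\sigma_N({\bf W}_\infty^r)+L^{-1}\sigma_N({\bf W}_2^r).$$
Use the lower bound for $p=4$ on the left and \eqref{upper2} for the last term. A sufficiently large constant $L$ gives the result.
\end{proof}

\begin{remark}\rm
For $d=2$ the estimate \eqref{Jcross} only allows $\lambda\asymp\ell^{1/3}$. For $2\le p<\infty$ the same proof then gives $\sigma_N({\bf W}_p^r)\gtrsim N^{-r}(\log N)^{r+1/3}$, which falls short of \eqref{upper2}. We do not determine the order for $d=2$, nor for $p<2$.
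\end{remark}

\begin{thebibliography}{99}

\bibitem{Al} R. Alexander: Geometric methods in the study of irregularities of distribution. Combinatorica 10: 115--136, 1990.

\bibitem{ARS} N. Alon, L. R\'onyai and T. Szab\'o: Norm-graphs: variations and applications. J. Combin. Theory Ser. B 76: 280--290, 1999.

\bibitem{Be84} J. Beck: Sums of distances between points on a sphere -- an application of the theory of irregularities of distribution to discrete geometry. Mathematika 31: 33--41, 1984.

\bibitem{Be87} J. Beck: Irregularities of distribution I. Acta Math. 159: 1--49, 1987.

\bibitem{BNU} D. Bilyk, S. Neumayer and T. Ullrich: The small ball problem for the Brownian sheet: sharp bounds via entropy numbers in $L_\infty$. arXiv:2611.09495, 2026.

\bibitem{CMS} B. Chazelle, J. Matou\v{s}ek and M. Sharir: An elementary approach to lower bounds in geometric discrepancy. Discrete Comput. Geom. 13: 363--381, 1995.

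\bibitem{DTU} D. D\~ung, V. Temlyakov and T. Ullrich: {\it Hyperbolic Cross Approximation.} Birkh\"auser, 2018.

\bibitem{Ha} G. Hal\'asz: On Roth's method in the theory of irregularities of point distributions. In: {\it Recent Progress in Analytic Number Theory}, Vol.~2, pp.~79--94, Academic Press, 1981.

\bibitem{Ka} J.-P. Kahane: Sur le chaos multiplicatif. Ann. Sci. Math. Qu\'ebec 9: 105--150, 1985.

\bibitem{KT} B. S. Kashin and V. N. Temlyakov: On best $m$-term approximations and the entropy of sets in the space $L^1$. Math. Notes 56: 1137--1157, 1994.

\bibitem{MT} Yu. Malykhin and V. Temlyakov: A remark on the entropy numbers of mixed smoothness classes. arXiv:2611.19907, 2026.

\bibitem{Ma95} J. Matou\v{s}ek: Tight upper bounds for the discrepancy of half-spaces. Discrete Comput. Geom. 13: 593--601, 1995.

\bibitem{Ma97} J. Matou\v{s}ek: On discrepancy bounds via dual shatter function. Mathematika 44: 42--49, 1997.

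\bibitem{Ma99} J. Matou\v{s}ek: {\it Geometric Discrepancy. An Illustrated Guide.} Springer, 1999.

\bibitem{MWW} J. Matou\v{s}ek, E. Welzl and L. Wernisch: Discrepancy and approximations for bounded VC-dimension. Combinatorica 13: 455--466, 1993.

\bibitem{Ne} E. Nelson: The free Markoff field. J. Funct. Anal. 12: 211--227, 1973.

\bibitem{NP} E. Novak and F. Pillichshammer: Intractability results for integration in tensor product spaces. arXiv preprint, 2024.

\bibitem{NW01} E. Novak and H. Wo\'zniakowski: Intractability results for integration and discrepancy. J. Complexity 17: 388--441, 2001.

\bibitem{Te15} V. N. Temlyakov: Constructive sparse trigonometric approximation and other problems for functions with mixed smoothness. Sb. Math. 206: 1628--1656, 2015.

\bibitem{TU} V. N. Temlyakov and T. Ullrich: Approximation of functions with small mixed smoothness in the uniform norm. J. Approx. Theory 277: 105718, 2022.

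\bibitem{Ul} M. Ullrich: Discrepancy and numerical integration for the worst measure. arXiv:2611.37951, 2026.

\bibitem{Ve} R. Vershynin: {\it High-Dimensional Probability.} Cambridge University Press, 2018.

\bibitem{We} N. Wengiel: Resolving Tusn\'ady's problem. arXiv:2611.06998, 2026.

\end{thebibliography}

\end{document}
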